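\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}

\title{Single faces and lower envelopes in $O(n\log n)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a set of $n$ line segments in the plane or, more generally, of $x$-monotone algebraic arcs of bounded degree.
We present a randomized algorithm that computes the face of the arrangement of $S$ containing a given point in $O(n\log n)$ expected time, which matches the known lower bound.
The best previous bounds were $O(n\alpha(n)\log n)$ for segments and $O(\lambda_{s+2}(n)\log n)$ for arcs that pairwise cross at most $s$ times.
The same approach gives a deterministic $O(n\log n)$-time algorithm for the lower envelope of $S$, which extends Hershberger's bound for segments to every fixed degree.
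\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ \emph{arcs} in the plane, each the graph of a continuous function on a closed bounded interval.
The arcs come from a fixed semialgebraic family.
That is, an arc is specified by $d=O(1)$ real parameters, and a fixed first-order formula over the reals tells whether a point lies on the arc with given parameters.
Segments, $x$-monotone circular arcs and pieces of graphs of bounded-degree polynomials are examples.

The \emph{vertices} of $S$ are the endpoints and intersection points of its arcs, and the \emph{faces} are the connected components of the complement of the union of the arcs.
The \emph{single face problem} asks for the boundary of the face that contains a given point $o$.
The \emph{lower envelope} of $S$ is the pointwise minimum of the arcs.

We make the usual general position assumptions.
Two arcs meet in at most $s$ points, for a constant $s\ge1$, and cross at each of them.
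No endpoint lies on another arc, no three arcs share a point, $o$ lies on no arc, and $o$ and the vertices have distinct abscissae.
We use the real RAM, in which semialgebraic problems of constant size, such as intersecting two arcs, take constant time.

An \emph{alternation} in a sequence is a subsequence $abab\cdots$ with $a\ne b$.
Let $\lambda_t(n)$ be the maximum length of a sequence over $n$ symbols with no two equal neighbors and no alternation of length $t+2$.
Both a face and the lower envelope have $O(\lambda_{s+2}(n))$ edges~\cite{GSS,SA}.
For segments the worst case is $\Theta(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function~\cite{HS,WS}.
Thus the output can be superlinear, but its size is always $o(n\log n)$.
On the other hand, sorting reduces to both problems, so they need $\Omega(n\log n)$ time in the algebraic computation tree model, already for segments.

\textbf{Related work.}
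Computing a single face is the basic step in planning a motion with two degrees of freedom.
Edelsbrunner et al.~\cite{EGS} solved the problem for segments in $O(n\alpha(n)\log^2 n)$ time, and Guibas et al.~\cite{GSS} for arcs in $O(\lambda_{s+2}(n)\log^2n)$ time.
Chazelle et al.~\cite{CEGSS} used randomization to reach $O(n\alpha(n)\log n)$ and $O(\lambda_{s+2}(n)\log n)$ expected time, respectively; see also de Berg et al.~\cite{BDS}.
Amato et al.~\cite{AGR} gave a deterministic $O(n\alpha^2(n)\log n)$ bound for segments.
Optimal algorithms are known in special cases where the face has linear size, such as rays~\cite{ABP}.

For the lower envelope, divide and conquer takes $O(\lambda_{s+2}(n)\log n)$ time, or $O(\lambda_s(n)\log n)$ for functions defined on the whole line~\cite{Atallah,SA}.
Hershberger~\cite{Hersh} improved the first bound to $O(\lambda_{s+1}(n)\log n)$.
This is optimal for segments, but it leaves a gap for circular arcs, and so does the second bound for cubic polynomials.

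The algorithms with a single logarithm all do work proportional to the size of an intermediate face or envelope on each of logarithmically many levels.
To our knowledge, it has remained open whether the resulting extra factor can be avoided, for a face of segments as well as for an envelope of curves.

\textbf{Our results.}
We compute a single face in $O(n\log n)$ expected time (Theorem~\ref{thm:face}) and the lower envelope in $O(n\log n)$ worst-case time (Theorem~\ref{thm:env}).
The hidden constants depend on the family of arcs and are large.
Our algorithms use the algebraic description of the arcs, so they do not cover abstract curves that are accessible only through an intersection oracle.
That case remains open, as does a deterministic optimal algorithm for the face.

\textbf{Our approach.}
Our pruning step resembles the strategy that Barba~\cite{Barba} used for geodesic farthest-point Voronoi diagrams.
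There, the distance functions needed by an incremental construction have superlinear total size.
Barba approximates the diagram from a random sample and keeps each remaining function only on a region known to contain its final cell.
The truncated functions have linear total size and still determine the correct diagram.

Our obstacle is of the same kind.
The face of a random sample approximates the desired face, but the number of conflicts between its trapezoids and the remaining arcs can be superlinear.
We therefore truncate each arc to the pieces that would appear on the face if that arc alone were inserted.
These pieces still determine the final face.
Their number may be superlinear too, but they are clustered: once trapezoids are grouped into regions of polylogarithmic size, the pieces of an arc meet only $O(1)$ regions on average (Lemma~\ref{lem:active}).

We exploit this by paying for one search per arc and region.
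The search takes place in the parameter space of the arcs and finds all conflicts with a much larger sample at once.
A round that starts from a sample of $n/k$ arcs costs $O(n\log k)$ for its searches and replaces $k$ by $k^{1-\eps}$.
These costs form a geometric series.
The individual conflicts are touched in only $O(\log\log n)$ rounds, at constant cost each.

The clustering rests on a known bound for Davenport--Schinzel sequences with few blocks~\cite{HS,Nivasch}.
The sampling arguments are in the style of Clarkson and Shor~\cite{CS}.
Grouping the trapezoids of a sample by planar separators was used for other problems by Eppstein et al.~\cite{EGSt} and Chan~\cite{Chan}.

\section{Preliminaries}

We write $\beta=\log^* n$ and use only that $\lambda_t(N)=O(N\beta)$ for fixed $t$ and $N=O(n)$~\cite{Szem}.
The boundary of a face consists of closed walks, called \emph{cycles}, one for each connected component of the union of the arcs that touches the face.
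In particular, an arc appears on at most one cycle.

\begin{lemma}[\cite{GSS}; see also {\cite[Chapters 5 and 6]{SA}}]\label{lem:gss}
Consider a face defined by $N$ arcs.
\begin{enumerate}
\item Cut any of its cycles at a vertex. Each edge can be labeled with one of four symbols reserved for its arc so that the labels along the cycle contain no alternation of length $s+4$.
\item The face can be computed in $O(\lambda_{s+2}(N)\log^2N)$ time.
\end{enumerate}
\end{lemma}

The sequence of arcs on a lower envelope has no alternation of length $s+4$ either~\cite{SA}.

\begin{lemma}[Consequence of~\cite{ChS}]\label{lem:search}
There is a constant $c_0\ge1$ such that $t\ge2$ semialgebraic subsets of $\mathbb R^d$ of constant complexity can be preprocessed in $O(t^{c_0})$ time as follows.
The space is divided into cells, each stored with the list of the sets that contain it and disjoint from the other sets.
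The cell containing a query point is found in $O(\log t)$ time.
\end{lemma}

This is point location in a cylindrical algebraic decomposition.
We apply it to sets of the form ``the parameters of all arcs that meet a given region of constant complexity''.
Such a set is semialgebraic of constant complexity by quantifier elimination.

A \emph{shadow} is a set $\{(x,y): x\in I,\ y<g(x)\}$, where $I$ is an open interval and $g$ is either an arc defined on $I$ or the constant $+\infty$.

\begin{lemma}[Consequence of~\cite{Mat,AM}]\label{lem:net}
There is a constant $\delta>0$ with the following property.
Given $\ell$ arcs and $2\le r\le \ell^\delta$, we can choose $O(r\log r)$ of them in $O(\ell\log r)$ deterministic time so that every shadow met by more than $\ell/r$ of the arcs is met by a chosen arc.
\end{lemma}

This is the standard construction of a $(1/r)$-net.
After linearization, each shadow corresponds to a Boolean combination of $O(1)$ halfspaces~\cite{AM}.
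A simplicial partition~\cite{Mat} with $r^{O(1)}$ classes reduces the input to $r^{O(1)}$ weighted representatives, from which the net is chosen greedily.

\subsection{Sequences with few blocks}

The next lemma is a weak form of known bounds~\cite{HS,Nivasch}, and we include its short proof.
What matters is that the coefficient of $N$ is constant.

\begin{lemma}\label{lem:blocks}
Let a sequence over $N$ symbols have no alternation of length $t+2$, where $t\ge1$.
If it is cut into $m$ contiguous blocks, then the number of pairs formed by a symbol and a block containing it is at most $2^{t-1}N+2m(2+\log m)^{t-1}$.
\end{lemma}
\begin{proof}
Add empty blocks until their number is a power of two, say $2^h<2m$.
We prove the bound $2^{t-1}N+2^h(1+h)^{t-1}$ by induction on $t$ and $h$.
It is clear for $h=0$.
For $t=1$, the occurrences of each symbol are consecutive, so a block shares at most one symbol with the earlier blocks, and the bound follows.

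Otherwise, split the blocks into two halves.
Let $N_0$ symbols occur in both halves, and let $N_1$ and $N_2$ occur only on the left and only on the right.
Restricted to the $N_0$ common symbols, neither half has an alternation of length $t+1$, because an occurrence in the other half would extend it.
By induction, the number of pairs is at most
\[
2^{t-1}(N_1+N_2)+2^hh^{t-1}+2\left(2^{t-2}N_0+2^{h-1}h^{t-2}\right)
\le 2^{t-1}N+2^h(1+h)^{t-1}.\qedhere
\]
\end{proof}

Both algorithms use the parameters
\[
\eps=\min\Bigl\{\frac1{14c_0},\frac\delta4\Bigr\},\qquad
b=\lceil\log^{2s+6}n\rceil,\qquad
k_{-1}=k_0=n,\qquad k_{i+1}=k_i^{1-\eps}\quad(i\ge0).
\]
Let $L$ be the last index with $k_L^\eps\ge b\log^4n$.
We assume that $n$ exceeds a suitable constant.
Then
\begin{equation}\label{eq:param}
L=O(\log\log n),\qquad k_L=\log^{O(1)}n,\qquad \sum_{i=-1}^{L}\log k_i=O(\log n).
\end{equation}

\section{Computing the lower envelope}

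We begin with the envelope, where the idea is easiest to see.
This section does not use that the arcs are bounded, so it also covers functions defined on the whole line.

A \emph{$k$-roof} is a function $E$ made of finitely many \emph{edges} whose intervals partition the line, apart from their endpoints.
Each edge is a piece of an arc of $S$ or of the constant $+\infty$, and the shadow of each edge is met by at most $k$ arcs of $S$.
We group consecutive edges into \emph{slabs}.
The \emph{list} of a slab consists of the arcs that meet the shadow of one of its edges.
Within a slab, the lower envelope of $S$ is the minimum of $E$ and the lower envelope of the list.

\begin{lemma}\label{lem:lists}
If a $k$-roof has $m\le n$ slabs, then their lists have total size $O(n+km\log^{s+1}n)$.
\end{lemma}
\begin{proof}
For each slab and each arc $a$ in its list, fix an abscissa, interior to an edge of the slab, at which $a$ is below the roof.
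At most $k-1$ other arcs are below the roof there.
Sample every arc independently with probability $1/k$.
With probability at least $\frac1k(1-\frac1k)^{k-1}\ge\frac1{ek}$, the arc $a$ is sampled and none of these others is.
In that case $a$ appears in the slab on the lower envelope of the sample.

Apply Lemma~\ref{lem:blocks} to that envelope, with the slabs as blocks.
The expected number of pairs of a sampled arc and a slab in which it appears is $O(n/k+m\log^{s+1}n)$.
Multiplying by $ek$ gives the claim.
\end{proof}

\emph{Stage $i$} consists of a $k_i$-roof with at most $b$ edges per slab, together with its lists.
Stage $0$ has a single edge at $+\infty$.
For $i\ge1$ we require that the number $m_i$ of slabs is at most $n/(k_i\log^{s+1}n)$.
By Lemma~\ref{lem:lists}, the lists of every stage have total size $O(n)$.

\begin{lemma}\label{lem:stage}
For $0\le i<L$, stage $i+1$ can be computed from stage $i$ in $O(n\log k_i)$ time.
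\end{lemma}
\begin{proof}
Write $k=k_i$ and $k'=k_{i+1}\ge\sqrt k$.
Consider a slab whose list has size $\ell\le bk$.
If $\ell\le k'$, leave the slab unchanged.
Otherwise let $r=\lceil \ell/k'\rceil$, so that $2\le r\le k^{2\eps}\le\ell^\delta$, and choose arcs from the list by Lemma~\ref{lem:net}.
In this slab, let the new roof be the minimum of the old roof and the chosen arcs.

The shadow of a new edge is met by no chosen arc, hence by at most $k'$ arcs of the list.
It is met by no other arc, because it lies below the old roof.
So we obtain a $k'$-roof.
The slab now has $t=O(b+\beta r\log r)\le k^{2\eps}$ edges, which we group into $\lceil t/b\rceil$ new slabs.

To compute the new lists, apply Lemma~\ref{lem:search} to the $t$ shadows, and store with each cell the new slabs whose lists contain the arcs of that cell.
This takes $O(t^{c_0+1})=O(\sqrt k)=O(\ell)$ time.
Locating each arc of the old list then takes $O(\log k)$ time, plus the number of slabs reported.

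The values of $r$ sum to $O(n/k')$, so $m_{i+1}=O\bigl(m_i+n\beta\log n/(bk')\bigr)$.
Both terms are $o(n/(k'\log^{s+1}n))$: the first because $k/k'=k^\eps\ge b$, and the second by the choice of~$b$.
Thus $m_{i+1}$ is as required, and the new lists have total size $O(n)$.
The time bound follows.
\end{proof}

\begin{theorem}\label{thm:env}
The lower envelope of $n$ arcs from a fixed semialgebraic family can be computed in $O(n\log n)$ deterministic time.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:stage} and~\eqref{eq:param}, we reach stage $L$ in $O(n\log n)$ time.
Its lists have total size $O(n)$, each has size at most $bk_L=\log^{O(1)}n$, and its roof has at most $bm_L\le n$ edges.
Standard divide and conquer~\cite{SA} finishes all slabs in $O(n\beta\log\log n)$ time.
\end{proof}

\section{Computing the face}

A face brings a new difficulty.
An arc can disconnect the face of a sample, and its conflicts in the part that it cuts off need not be clustered.
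We will discard those conflicts.

We enclose $S$ and $o$ in a triangle, formed by three extra segments in general position that cross at its corners.
These segments are present in every arrangement below, and they are removed at the end.
For $R\subseteq S$, let $f(R)$ be the face containing $o$ in the arrangement of $R$.

Draw vertical \emph{walls} up and down from each vertex to the next arc.
They divide $f(R)$ into a set $T(R)$ of $O((|R|+1)\beta)$ \emph{trapezoids}.
Each trapezoid has a floor and a ceiling, which are pieces of arcs, and at most four walls.
Each wall inside the face borders two trapezoids.
We regard trapezoids as open sets, and write $c(\Delta)$ for the number of arcs of $S$ that meet $\Delta$.
An arc meets a trapezoid in $O(1)$ connected pieces.

\subsection{First phase: the samples}

We need the usual exponential decay bound, in the form that applies to a single face~\cite{BDS,AMS}.

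\begin{lemma}\label{lem:decay}
Let $R$ contain each arc independently with probability $q\ge1/n$.
Then
\[
\E\Bigl[\sum_{\Delta\in T(R)}e^{q\,c(\Delta)/2}\Bigr]=O(qn\beta).
\]
In particular, $\E\bigl[\sum_\Delta c(\Delta)\bigr]=O(n\beta)$.
Moreover, for any constant $C$, the probability that some trapezoid has $c(\Delta)>Cq^{-1}\ln n$ is $O(n^{2-C/2})$.
\end{lemma}
\begin{proof}
A trapezoid $\Delta$ that can occur is defined by $j\le6$ arcs of $S$.
It belongs to $T(R)$ exactly when these arcs are in $R$, the $c=c(\Delta)$ arcs meeting it are not, and $\Delta$ lies in the same face as $o$.
Let $\pi_q$ be the probability of the last event, given the first two.
Additional arcs can only disconnect $\Delta$ from $o$, so $\pi_q\le\pi_{q/2}$.
Since $(1-q)e^{q/2}\le1-q/2$,
\[
q^j(1-q)^c\,\pi_q\,e^{qc/2}\le 2^6(q/2)^j(1-q/2)^c\,\pi_{q/2}.
\]
Summed over $\Delta$, the right side is $2^6$ times the expected number of trapezoids for a sample of rate $q/2$, which is $O(qn\beta)$.
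The other claims follow from $qc/2\le e^{qc/2}$ and from Markov's inequality.
\end{proof}

Let $R_{-1}=R_0=\emptyset$.
For $1\le i\le L$, obtain $R_i$ from $R_{i-1}$ by adding each remaining arc independently with a probability $p_i$, chosen so that every arc belongs to $R_i$ with probability $1/k_i$.
As $k_{i-1}\ge2k_i$, we have $1/(2k_i)\le p_i\le1/k_i$.
Write $T_i=T(R_i)$.
For all $i\ge-1$,
\begin{equation}\label{eq:sizes}
\E|T_i|=O(n\beta/k_i),\qquad \E\Bigl[\sum_{\Delta\in T_i}c(\Delta)\Bigr]=O(n\beta).
\end{equation}

The trapezoids of $T_i$, joined across their common walls, form a planar graph of degree at most four.
By planar separators~\cite{Fred}, we can delete $O(|T_i|/\sqrt b)$ of its edges so that every component has at most $b$ nodes, in $O(|T_i|\log n)$ time.
Nothing is deleted if $|T_i|\le b$.
We call the components the \emph{regions of level $i$}, and the deleted walls the \emph{fences of level $i$}.
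They depend only on $R_i$.
Levels $-1$ and $0$ have one region each.

We compute every $f(R_i)$ from scratch by Lemma~\ref{lem:gss}.
We then compute its trapezoids, its regions and a planar point location structure.
Since $k_L\ge\log^4n$, this takes $O(n)$ expected time over all levels.

\subsection{Pruning the arcs}

Let $a\in S\setminus R$.
A \emph{chord} of $a$ is a connected component of $a\cap f(R)$.
It is \emph{exposed} with respect to $R$ if it lies on the boundary of $f(R\cup\{a\})$.
Thus the exposed chords are exactly the edges that $a$ contributes to $f(R\cup\{a\})$.
Since faces shrink when arcs are added, we have the following.

\begin{observation}\label{obs:mono}
If $R\subseteq R'$ and $a\notin R'$, then every exposed chord of $a$ with respect to $R'$ is contained in an exposed chord with respect to $R$.
\end{observation}

A pair $(a,\Pi)$ is \emph{$i$-active} if $a\in S\setminus R_i$, $\Pi$ is a region of level $i-1$, and a chord of $a$ that is exposed with respect to $R_i$ meets a trapezoid of $\Pi$.
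Let $A_i$ be the set of these pairs.
The set $A_0$ pairs every arc with the single region of level $-1$.
The shift of one level in this definition is deliberate: it fixes the regions before the arcs of $R_i\setminus R_{i-1}$ are drawn.

\begin{lemma}\label{lem:active}
For $0\le i\le L$, it holds that $\E|A_i|=O(n)$.
\end{lemma}
\begin{proof}
Let $i\ge1$, fix $R_{i-1}$, and let $W$ be the set of fences of level $i-1$.
For $a\notin R_{i-1}$, let $X_a$ be the number of regions of level $i-1$ met by the chords of $a$ that are exposed with respect to $R_i\setminus\{a\}$.
The value $X_a$ is independent of whether $a$ belongs to $R_i$.
Hence, with all expectations conditioned on $R_{i-1}$,
\begin{equation}\label{eq:back}
\E|A_i|\le\E\Bigl[\sum_{a\notin R_{i-1}}X_a\Bigr]=\frac1{p_i}\,\E\Bigl[\sum_{a\in R_i\setminus R_{i-1}}X_a\Bigr].
\end{equation}
For $a\in R_i\setminus R_{i-1}$, the chords in question are the edges of $f(R_i)$ on $a$.
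So the last sum concerns a single face.

Label the cycles of $f(R_i)$ as in Lemma~\ref{lem:gss}.
Cut them into blocks at every point where they meet a fence, including the endpoints of the fences.
An edge that is cut gives its label to each of its parts, which creates no new alternation.
A curve that follows a block just inside $f(R_i)$ stays in $f(R_{i-1})$ and crosses no fence.
Therefore all edges of a block that lie on arcs of $R_i\setminus R_{i-1}$ are in the same region.
It follows that the last sum in~\eqref{eq:back} is at most the number of pairs of a symbol and a block containing it.

Let $Y$ be the number of crossings between fences and arcs of $R_i\setminus R_{i-1}$.
The cycles pass through any point $O(1)$ times, so there are $O(|W|+Y)$ cuts.
Each arc appears on at most one cycle.
Applying Lemma~\ref{lem:blocks} to every cycle, with $t=s+2$, gives
\[
\sum_{a\in R_i\setminus R_{i-1}}X_a=O\bigl(1+|R_i|+(|W|+Y)\log^{s+1}n\bigr).
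\]
An arc crosses a fence at most once, and it then meets the adjacent trapezoids.
So the conditional expectation of $Y$ is at most $p_i|W|c^*$, where $c^*$ is the maximum of $c(\Delta)$ over $T_{i-1}$.

Now average over $R_{i-1}$.
We have $1/p_i\le2k_i\le 2k_{i-1}$, $\E|R_i|=n/k_i$ and $\E|W|=O(n\beta/(k_{i-1}\sqrt b))$.
By Lemma~\ref{lem:decay}, $c^*=O(k_{i-1}\log n)$ except with probability $O(n^{-3})$, and $|W|c^*=O(n^3)$ always.
Substituting in~\eqref{eq:back},
\[
\E|A_i|=O\Bigl(n+\frac{n\beta\log^{s+2}n}{\sqrt b}\Bigr)=O(n).\qedhere
\]
\end{proof}

Next we show how to recognize the exposed chords, even from an incomplete list of conflicts.

\begin{lemma}\label{lem:trace}
Suppose that $T(R)$ is known.
Suppose also that for each $a\in S\setminus R$ we are given a set $K(a)$ of trapezoids met by $a$, which includes every trapezoid met by an exposed chord of $a$.
Then all exposed chords, each divided into its pieces within trapezoids, can be computed in $O(n+|T(R)|+\sum_a|K(a)|)$ time.
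\end{lemma}
\begin{proof}
Build a breadth-first tree on the trapezoids, joined across walls and rooted at the one containing $o$.
Number the floors and ceilings in their order along the cycles of $f(R)$.
For each $a$, list its crossings with the floors and ceilings of the trapezoids in $K(a)$.
One radix sort over all arcs puts each list in the order of the cycles; the at most $s$ crossings on one floor or ceiling are compared directly.
We then treat the arcs one at a time, marking the trapezoids of $K(a)$ with pointers to their crossings.

If $K(a)$ is empty, then $a$ has no exposed chord.
Otherwise, let $\Delta^*$ be a trapezoid of $K(a)$ closest to the root.
If $\Delta^*$ is not the root, consider the trapezoids before it on its tree path, together with the walls along this path.
Their union is connected and contains $o$, and we claim that $a$ avoids it.
Indeed, the first point of $a$ on a curve from $o$ inside this union would lie on an exposed chord.
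That chord would meet a trapezoid closer to the root than $\Delta^*$, which is impossible.

Hence the component of $\Delta^*\setminus a$ next to the last wall, or the one containing $o$ if $\Delta^*$ is the root, lies in $f(R\cup\{a\})$.
Its boundary contains a piece of $a$.
This gives, in constant time, a side of an exposed chord.

From there we follow the cycle of $f(R\cup\{a\})$.
Along a chord, we move from trapezoid to trapezoid in constant time each.
At an endpoint of $a$, we turn around.
When a chord ends on a cycle of $f(R)$, the boundary continues along that cycle up to its next crossing with $a$, where another exposed chord begins.
By the assumption on $K(a)$, this crossing is in our list.
The list contains only true crossings, so it is the next entry on that cycle, and we jump to it in constant time.

The arc $a$ appears on only one cycle of $f(R\cup\{a\})$, so the walk finds all its exposed chords.
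It visits only trapezoids of $K(a)$, each $O(1)$ times.
\end{proof}

\subsection{Preprocessing the regions}

For $1\le i\le L$, an \emph{$i$-triple} is a triple $(\Delta'',\Delta',\Delta)\in T_{i-2}\times T_{i-1}\times T_i$ with nonempty intersection.
It \emph{belongs} to the region of level $i-2$ that contains $\Delta''$.
An arc \emph{meets} the triple if it meets $\Delta''\cap\Delta'\cap\Delta$, which is a region of constant complexity.

A trapezoid $\Delta\in T_i$ lies in $f(R_{i-1})$ and is met by no arc of $R_{i-1}$.
So it passes through a left-to-right sequence of trapezoids of $T_{i-1}$, joined by walls.
We find this sequence with one point location and a walk, and do the same in $T_{i-2}$.
Merging the two sequences gives the triples of $\Delta$.
Thus all $i$-triples are found in $O(|T_i|\log n)$ time, plus constant time per triple.
For each region of level $i-2$, we apply Lemma~\ref{lem:search} to the triples that belong to it.

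Fix a large constant $C$.
We call the samples \emph{good} if the following two conditions hold.
\begin{enumerate}
\item For every $j$, each $\Delta\in T_j$ has $c(\Delta)\le Ck_j\ln n$.
\item For every $i\ge1$, each trapezoid of $T_{i-2}$ is met by at most $2C(k_{i-2}/k_i)\ln n$ arcs of $R_i$.
\end{enumerate}
The first condition is controlled by Lemma~\ref{lem:decay}.
For the second, fix $R_{i-2}$ and a trapezoid that satisfies the first.
Each arc meeting it enters $R_i$ independently with probability at most $1/k_i$, so a Chernoff bound gives failure probability at most $n^{-C/3}$.
Hence the samples are good with probability $1-O(n^{3-C/3})$.

\begin{lemma}\label{lem:prep}
Suppose that the samples are good, and let $k=k_{i-2}$.
The search structures for the $i$-triples are built in $O(|T_i|\log n+|T_{i-2}|\sqrt k)$ time.
Given an arc and a region of level $i-2$, they report the triples of that region met by the arc in $O(\log k)$ time, plus constant time per triple.
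\end{lemma}
\begin{proof}
Let $\Delta''\in T_{i-2}$ be met by $y$ arcs of $R_i$.
Since $k_i\ge k^{1-2\eps}$, we have $y=O(k^{2\eps}\log n)$.
These arcs have $O(y^2)$ endpoints and crossings in the closure of $\Delta''$, counting crossings with its floor and ceiling.
Every wall of $T_{i-1}$ or $T_i$ that enters $\Delta''$ starts at one of these points.

The vertical lines through these points, together with the $y$ arcs, cut $\Delta''$ into $O((y+1)^3)$ parts.
Each part meets at most one triple.
A region therefore has $O(bk^{6\eps}\log^3n)\le k^{7\eps}$ triples.
Its structure is built in $O(k^{7\eps c_0})=O(\sqrt k)$ time and is searched in $O(\log k)$ time.
There are at most $|T_{i-2}|$ regions.
\end{proof}

\section{Inserting the remaining arcs}

We carry the exposed chords from one sample to the next, and then insert all remaining arcs at once.

\subsection{Algorithmic description}

Round $i$, for $1\le i\le L$, starts from $A_{i-1}$ and has three steps.
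\begin{enumerate}
\item For each $(a,\Pi)\in A_{i-1}$ with $a\notin R_i$, report the $i$-triples of $\Pi$ that $a$ meets.
Let $K(a)$ consist of the third components of all triples reported for $a$.
\item Use Lemma~\ref{lem:trace} to find the chords that are exposed with respect to $R_i$.
\item For each triple $(\Delta'',\Delta',\Delta)$ reported for $a$, test whether one of the $O(1)$ exposed pieces of $a$ in $\Delta$ meets $\Delta'$.
If so, pair $a$ with the region of level $i-1$ that contains $\Delta'$.
\end{enumerate}
Duplicates are removed by marking trapezoids and regions, one arc at a time.

\begin{lemma}\label{lem:round}
Round $i$ computes $A_i$ and all chords that are exposed with respect to $R_i$.
If the samples are good, then, apart from the preprocessing, it takes time
\[
O\Bigl(n+|T_i|+|A_{i-1}|\log k_{i-2}+\sum_{j=i-2}^{i}\ \sum_{\Delta\in T_j}c(\Delta)\Bigr).
\]
\end{lemma}
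\begin{proof}
Let $z$ be a point on a chord of $a$ that is exposed with respect to $R_i$, and suppose that $z$ lies on no wall of the three decompositions.
Then $z$ lies in a unique $i$-triple, which belongs to some region $\Pi$ of level $i-2$.
By Observation~\ref{obs:mono}, $z$ is also on an exposed chord with respect to $R_{i-1}$.
Hence $(a,\Pi)\in A_{i-1}$, and Step~1 reports the triple of $z$.

Only finitely many points of $a$ lie on walls.
So $K(a)$ contains every trapezoid of $T_i$ met by an exposed chord, as Lemma~\ref{lem:trace} requires.
For the same reason, Step~3 produces every $i$-active pair.
Every pair that it produces is active by definition.

Step~1 makes at most $|A_{i-1}|$ searches.
A triple belongs to only one region, so it is reported at most once for each arc.
Along an arc, the current triple changes only where the arc enters or leaves a trapezoid of one of the three decompositions.
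The number of reported triples is thus bounded, up to a constant factor, by the double sum.
The claim follows from Lemmas~\ref{lem:trace} and~\ref{lem:prep}.
\end{proof}

\subsection{The last insertion}

After round $L$, let $S_\Delta$ be the set of arcs that have an exposed chord meeting the trapezoid $\Delta\in T_L$.
For each $\Delta$, remove from $f(R_L)$ the parts of the arcs of $S_\Delta$ that lie in the closure of $\Delta$.
Let $F$ be the connected component of the remainder that contains $o$.
The next lemma shows that pruning has lost nothing.

\begin{lemma}\label{lem:exact}
It holds that $F=f(S)$.
\end{lemma}
\begin{proof}
We removed only points on arcs of $S$, so $f(S)\subseteq F$.
If the inclusion is strict, some curve in $F$ starting at $o$ meets an arc of $S$.
Let $z$ be its first point on an arc, say on $a$.
The curve lies in $f(R_L)$, so $a\notin R_L$.
Before reaching $z$ it lies in $f(R_L\cup\{a\})$, so $z$ is on an exposed chord of $a$.
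This chord meets a trapezoid whose closure contains $z$.
Hence $z$ was removed, a contradiction.
\end{proof}

\begin{lemma}\label{lem:finish}
If the samples are good, then $F$ can be computed from the sets $S_\Delta$ in time $O\bigl(\beta(\log\log n)^2\sum_{\Delta\in T_L}(1+c(\Delta))\bigr)$.
\end{lemma}
\begin{proof}
Fix $\Delta$.
Since $F$ is connected, each component of $F\cap\Delta$ either contains $o$ or borders a wall of $\Delta$ along an interval.
Clip the floor, the ceiling and the arcs of $S_\Delta$ to the vertical strip spanned by $\Delta$.
In the arrangement of the clipped arcs, every component of the second kind lies in the unbounded face.

Compute this face by Lemma~\ref{lem:gss}, breaking ties between abscissae lexicographically.
If $o\in\Delta$, compute the face of $o$ as well.
Decompose these faces into small trapezoids by a plane sweep, and keep those inside $\Delta$.
As $|S_\Delta|\le c(\Delta)\le Ck_L\ln n=\log^{O(1)}n$, this takes $O((1+c(\Delta))\beta(\log\log n)^2)$ time.

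Along each wall of $T_L$, merge the sorted lists of small trapezoids on its two sides, and join those that share an interval.
A graph search from $o$ now reaches exactly the small trapezoids that make up $F$.
Erasing their vertical sides and concatenating consecutive pieces of the same edge gives the cycles of $F$.
These steps are linear in the number of small trapezoids.
\end{proof}

We can now add up the costs.

\begin{theorem}\label{thm:face}
Let $S$ be a set of $n$ segments, or of $n$ arcs from a fixed semialgebraic family, in general position.
The face of the arrangement of $S$ that contains a given point can be computed in $O(n\log n)$ expected time.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:round} and~\ref{lem:exact}, the output is correct for every choice of the samples.
The running time is always bounded by a polynomial in $n$ that does not depend on $C$.
For large enough $C$, samples that are not good therefore contribute $O(1)$ to its expectation.

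For good samples we use the bounds of Lemmas~\ref{lem:prep}, \ref{lem:round} and~\ref{lem:finish}.
These bounds are nonnegative, so it suffices to take their unconditional expectations.
By~\eqref{eq:sizes} and Lemma~\ref{lem:active}, round $i$ and its preprocessing contribute $O(n\log k_{i-2}+n\beta)$.
The last insertion contributes $O(n\beta^2(\log\log n)^2)$.
By~\eqref{eq:param}, the total is
\[
O\Bigl(n\sum_{i=-1}^{L}\log k_i+n\beta\log\log n+n\beta^2(\log\log n)^2\Bigr)=O(n\log n).\qedhere
\]
\end{proof}

\end{document}
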